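\documentclass{amsart}

\usepackage[left=25mm,right=25mm,top=25mm,bottom=25mm]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\M}{{\mathcal M}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\U}{{\mathcal U}}
\newcommand{\En}{{\mathcal E}}
\newcommand{\NN}{{\mathcal N}}
\newcommand{\VV}{{\mathbb V}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\den}{{\mathfrak n}}
\newcommand{\Mod}{\mathrm{Mod}_g}
\newcommand{\hor}{\mathrm{hor}}
\newcommand{\HS}{\mathrm{HS}}

\begin{document}

\title{The Weil--Petersson form and the middle cohomology of $\M_{g,n}$ in large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Harer and Zagier showed that the rational cohomology of the moduli space of genus $g$ curves has dimension at least $(2g)!$, up to an exponential factor. Their calculation does not reveal the degrees in which these classes lie. We prove that all but a superexponentially small proportion of them lie in degrees $3g+o(g)$, that is, near the middle dimension. The underlying bound also holds with marked points, with symplectic coefficients, and uniformly over finite covers. The proof combines a bounded primitive for the Weil--Petersson form with a heat operator that can only distort a hyperbolic surface by a bounded amount.
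\end{abstract}

\maketitle

\section{Introduction} \label{introduction}

Let $\M_{g,n}$ be the moduli space of smooth complex curves of genus $g$ with $n$ marked points, let $\M_g=\M_{g,0}$, and write $b_k$ for the $k$th rational Betti number. For $n\geq1$, the same orbifold parametrises bordered hyperbolic surfaces and also metric ribbon graphs. Do \cite{do} and Mondello \cite{mon} showed that the Weil--Petersson form of the first description degenerates to Kontsevich's form \cite{kon} on the second as the boundary lengths grow, and Do applied this to the intersection theory of tautological classes. In this paper we let the genus grow instead, and we use the Weil--Petersson form to study the rest of the cohomology.

The rest is nearly all of it. Using ribbon graphs, Harer and Zagier \cite{har-zag} proved that the topological Euler characteristics satisfy
\begin{equation} \label{harer-zagier}
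|e(\M_g)| \sim \frac{(2g)!}{2g^2(2\pi)^{2g}} \qquad \text{and} \qquad |e(\M_{g,1})| \sim \frac{(2g)!}{g(2\pi)^{2g}}.
\end{equation}
It is an old problem to find the classes that these formulas predict. The cohomology of $\M_g$ is tautological up to degree about $2g/3$ \cite{har1,mad-wei} and vanishes above degree $4g-5$ \cite{har2}. Chan, Galatius and Payne \cite{cgp} found exponentially many classes in degree $4g-6$, and Payne and Willwacher \cite{pay-wil} found exponentially many in further degrees. Borinsky \cite{bor} showed that the top weight part grows superexponentially, although on a scale far below $(2g)!$. As far as we know, no previous result confines the classes counted by \eqref{harer-zagier} to a range of $o(g)$ degrees. We prove the following.

\begin{theorem} \label{main}
Fix $n\geq0$ and real numbers $\epsilon,A>0$. For all sufficiently large $g$,
\[
\sum_{|k-3g|\geq\epsilon g} b_k(\M_{g,n}) \leq e^{-Ag}\,(2g)!.
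\]
\end{theorem}

Since $A$ is arbitrary, this bound is negligible in comparison with \eqref{harer-zagier}.

\begin{theorem} \label{concentration}
Let $n=0$ or $n=1$. There is a sequence $\epsilon_g\to0$ such that, for large $g$,
\[
\sum_{|k-3g|\geq\epsilon_g g} b_k(\M_{g,n}) \leq e^{-g/\epsilon_g}\sum_k b_k(\M_{g,n}).
\]
In particular, the largest Betti number of $\M_{g,n}$ occurs in degree $3g+o(g)$.
\end{theorem}

Both results come from a statement about the mapping class group $\Mod$ of a closed surface $\Sigma$ of genus $g$. Let $\VV=H^1(\Sigma;\R)$. The statement is uniform over subgroups, so it covers moduli spaces of spin curves and of curves with level structure.

\begin{theorem} \label{general}
Fix an integer $j\geq0$ and real numbers $\epsilon,A>0$. For all sufficiently large $g$, every finite index subgroup $\Gamma\subseteq\Mod$ and every $k$ with $|k-(3g-3)|\geq\epsilon g$,
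\[
\dim H^k(\Gamma;\VV^{\otimes j}) \leq [\Mod:\Gamma]\;e^{-Ag}\,(2g)!.
\]
\end{theorem}

The closest earlier results concern a fixed genus. Gromov \cite{gro} showed that a bounded primitive for a K\"ahler form produces a spectral gap on forms outside the middle degree. McMullen \cite{mcm} found such a primitive on Teichm\"uller space and deduced that the $L^2$ cohomology of moduli space is concentrated in the middle degree. Passing from $L^2$ cohomology to ordinary cohomology normally requires a sequence of ever larger covers, or of ever larger quotients of spaces of a fixed dimension \cite{deg-wal,luc,abbg,abfg}. We follow the same trace method, but we take no cover and the dimension tends to infinity. For the distribution of the Betti numbers of the compactified spaces in the opposite regime, where $g$ is fixed and $n$ grows, see \cite{cho-kie}.

Two features of large genus drive the proof. First, Gromov's gap is proportional to $g$ in the degrees that we consider, so running the heat flow for a long but fixed time gains an arbitrary factor $e^{-Ag}$. Second, a typical surface of large genus has few self-maps of bounded distortion, so little is lost in descending from Teichm\"uller space to moduli space. The difficulty is that Weil--Petersson Brownian motion can distort small regions of a surface enormously, and the heat kernel is not supported on maps of bounded distortion. Our main task is to construct an operator which has this support property, which retains the gap, and which still detects cohomology.

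The paper is organised in the following way.
\begin{itemize}
\item In Section~\ref{background}, we state the results that we use on Weil--Petersson geometry, volumes and heat semigroups.
\item In Section~\ref{large-genus}, we prove estimates for hyperbolic surfaces that are uniform in the genus, and we count self-maps of bounded distortion.
\item In Section~\ref{heat-operator}, we represent cohomology classes by forms of small energy and construct the modified heat operator.
\item In Section~\ref{applications}, we prove Theorems~\ref{general}, \ref{main} and \ref{concentration}, and we interpret them in terms of ribbon graphs.
\end{itemize}

\section{Background} \label{background}

Throughout, $g\geq3$ and $N=3g-3$, and the integer $j$ is fixed. The letter $C$ denotes a positive constant that depends at most on $j$ and may change from line to line. Any further dependence is shown by a subscript. No constant depends on $g$, $k$ or $\Gamma$ unless this is indicated. Laplacians are negative semidefinite.

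\subsection{Moduli spaces of hyperbolic surfaces}

Teichm\"uller space $\T$ is the space of hyperbolic metrics $\rho$ on $\Sigma$, modulo diffeomorphisms isotopic to the identity. It has real dimension $2N$. Its tangent space at $X$ consists of the trace-free, divergence-free symmetric $2$-tensors on $X$, which we call \emph{TT tensors}. These are the real parts of holomorphic quadratic differentials, and the Weil--Petersson metric is their $L^2$ inner product. Its normalisation will not matter. We write $h_1,\ldots,h_{2N}$ for an orthonormal basis.

A path of hyperbolic metrics is \emph{horizontal} if its velocity is always TT. Such a path keeps the area form fixed. Every smooth path in $\T$ has a horizontal lift, and it is a geodesic exactly when the acceleration of that lift is orthogonal to the TT tensors \cite{tro}.

\begin{proposition} \label{wp-facts}
The Weil--Petersson metric is K\"ahler and has the following properties.
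\begin{enumerate}
\item[(a)] Its sectional curvature is negative, any two points are joined by a unique geodesic, and the length $\ell_c$ of a closed geodesic $c$ is a convex function \cite{tro,wol1,wol2}.
\item[(b)] In terms of harmonic Beltrami differentials, its curvature tensor is a constant multiple of
\[
\int_X D(\mu_1\bar\mu_2)\,\mu_3\bar\mu_4\,dA+\int_X D(\mu_1\bar\mu_4)\,\mu_3\bar\mu_2\,dA,
\]
where $D=2(2-\Delta)^{-1}$ has a positive kernel and $D1=1$ \cite{tro,wol1}.
\item[(c)] If $c$ and $c'$ are disjoint simple closed geodesics, then $\langle\nabla\ell_c,\nabla\ell_{c'}\rangle\geq0$ and $|\nabla\ell_c|^2\geq\ell_c/C$ \cite{rie}.
\item[(d)] Its K\"ahler form is $\omega=d\theta$ for a real $1$-form $\theta$ on $\T$ with $|\theta|^2\leq Cg$ \cite{mcm}.
\end{enumerate}
\end{proposition}

In part (d), McMullen's primitive is given by the Bers embedding. Nehari's theorem bounds this quadratic differential pointwise by an absolute constant, and the stated bound follows by integrating over the surface.

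Let $\U\subset\T$ be the set of surfaces with systole greater than $\frac12$. Its image in moduli space is relatively compact. By the collar lemma, simple closed geodesics of length at most $1$ are disjoint. Fix a smooth function $\beta:\R_+\to[0,1]$ which equals $1$ on $(0,\frac34]$ and vanishes on $[1,\infty)$, and put
\[
\sigma(X)=\sum_c\beta(\ell_c)\leq 3g,
\]
where the sum is over unoriented simple closed geodesics.

\subsection{Weil--Petersson volumes}

Let $V_{g,n}(\mathbf L)$ be the volume of the moduli space of hyperbolic surfaces with geodesic boundary lengths $\mathbf L$, and let $V_{g,n}=V_{g,n}(\mathbf 0)$. We use Mirzakhani's integration formula \cite{mir1}, together with the following bounds.

\begin{proposition} \label{volume-facts}
We have $V_{g,n}(\mathbf L)\leq e^{(L_1+\cdots+L_n)/2}\,V_{g,n}$ and $V_{g,n}\leq C^{2g-2+n}(2g-2+n)!$ for all stable $(g,n)$.
\end{proposition}

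The first bound is in \cite{mir2}. The second follows from $V_{g,n+1}\leq C(2g-2+n)V_{g,n}$, which is also in \cite{mir2}, and the asymptotics of $V_{g,0}$ in \cite{mir-zog}.

\subsection{Forms and heat semigroups}

Give the flat bundle $\VV^{\otimes j}$ over $\T$ the metric induced by the $L^2$ norm of harmonic $1$-forms. Write its flat connection as $\nabla+\Theta$, with $\nabla$ metric and $\Theta$ symmetric. Let $E=\Lambda^kT^*\T\otimes\VV^{\otimes j}$. We use $d$ for the exterior derivative coupled to the \emph{metric} connection, so the flat differential is $d+\Theta\wedge$. If $R$ is the Weitzenb\"ock endomorphism of $\Lambda^kT^*\T$, then the \emph{energy} of a section $u$ of $E$ is
\[
\En(u)=\|\nabla u\|^2+\langle Ru,u\rangle.
\]
For $\Gamma$-invariant sections, integrals are taken over a fundamental domain.

We will use the Feynman--Kac formula \cite{gun}. On an open subset of a Riemannian manifold, the semigroup of $\nabla^*\nabla+R$ with Dirichlet boundary conditions is
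\[
u\longmapsto\EE_y\big[{\mathcal P}_t\,u(y_t)\big].
\]
Here $y_t$ is the diffusion with generator $\Delta$ started at $y$, and paths that have left the open set contribute zero. The map ${\mathcal P}_t$ is parallel transport damped by $R$, and $\|{\mathcal P}_t\|\leq e^{t\sup\|R\|}$. Subtracting a scalar potential $P$ from the operator inserts the factor $\exp\int_0^tP(y_s)\,ds$. Tensoring with a flat bundle of Hilbert spaces inserts its parallel transport.

The scalar Dirichlet heat kernel of $\U$ satisfies
\begin{equation} \label{heat-bound}
p_t(X,X')\leq(4\pi t)^{-N}.
\end{equation}
Indeed, Proposition~\ref{wp-facts}(a) and Laplacian comparison show that the Euclidean heat kernel, evaluated at the Weil--Petersson distance, is a supersolution. The maximum principle then gives \eqref{heat-bound}, as in \cite{che-yau}.

\section{Hyperbolic surfaces with large genus} \label{large-genus}

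Every surface in $\U$ has injectivity radius greater than $\frac14$. The mean value inequality for holomorphic quadratic differentials therefore gives
\begin{equation} \label{mean-value}
|h(q)|+|\nabla h(q)|\leq C\|h\|_{L^2(B(q,1/8))}
\end{equation}
for every TT tensor $h$ and every $q\in X$. So each component of $h(q)$ or $\nabla h(q)$ is a linear functional of $h$ with norm at most $C$. In particular,
\begin{equation} \label{bergman}
\sum_\alpha\big(|h_\alpha(q)|^2+|\nabla h_\alpha(q)|^2\big)\leq C.
\end{equation}
We will repeatedly use the fact that exterior or interior multiplication by a vector $\xi$ has operator norm $|\xi|$, whatever the dimension. Write $e^\alpha$ and $\iota_\alpha$ for these operators in the basis $h_\alpha$.

\begin{lemma} \label{curvature}
On $\U$ we have $\|R\|\leq Cg$ and $\|\Theta\wedge\|\leq C$. For compactly supported $u$,
\[
\big|\En(u)-\|du\|^2-\|d^*u\|^2\big|\leq C\|u\|^2.
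\]
\end{lemma}

\begin{proof}
Proposition~\ref{wp-facts}(b) writes the curvature tensor as an integral, against the kernel of $D$, of a bounded number of tensor products of four evaluation functionals. The kernel has total mass $4\pi(g-1)$. Each such product contributes to $R$ a composition of four exterior or interior multiplications, so $\|R\|\leq Cg$.

When $j=1$, the variation of the $L^2$ norm shows that $\Theta_\alpha=\Theta(h_\alpha)$ is, up to sign, the compression to harmonic $1$-forms of pointwise multiplication by $\frac12h_\alpha$. By \eqref{bergman}, the operators $\sum e^\alpha\otimes h_\alpha(q)$ and $\sum h_\alpha(q)^2$ have norm at most $C$ for each $q$. Hence so do $\vartheta=\Theta\wedge$ and $\sum\Theta_\alpha^2$. The same bounds follow for general $j$ by the Leibniz rule. The curvature of $\nabla$ on $\VV^{\otimes j}$ is $-[\Theta_\alpha,\Theta_\beta]$. Up to sign, its contribution to the Weitzenb\"ock formula is
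\[
\sum e^\alpha\iota_\beta[\Theta_\alpha,\Theta_\beta]=\vartheta\vartheta^*+\vartheta^*\vartheta-\sum\Theta_\alpha^2,
\]
which is bounded.
\end{proof}

Next, we control second derivatives along horizontal paths. A superscript $\circ$ denotes the trace-free part of a tensor.

\begin{lemma} \label{second-order}
Let $X\in\U$. Let $\rho_t$ be a horizontal path through $X$ with initial velocity $h$, and let $h'_t$ be TT for $\rho_t$, with $h'_0=h'$. Modulo TT tensors,
\[
\dot h'_0=\tfrac12\langle h,h'\rangle\rho+({\mathcal L}_W\rho)^\circ,
\]
where the vector field $W=W(h,h')$ depends only on $h$ and $h'$. Moreover, the following hold.
\begin{enumerate}
\item[(a)] For each unit vector $\xi\in T_qX$, the bilinear form $(h,h')\mapsto\langle W(h,h')(q),\xi\rangle$ has trace norm at most $C$.
\item[(b)] If $\rho^\alpha_t$ is the horizontal lift of the geodesic with velocity $h_\alpha$, then $|\sum_\alpha\ddot\rho^\alpha_0|\leq C$ pointwise on $X$.
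\end{enumerate}
\end{lemma}

\begin{proof}
Differentiating the condition that $h'_t$ is trace-free gives the trace of $\dot h'_0$. Every trace-free symmetric tensor is uniquely the sum of a TT tensor and a tensor $({\mathcal L}_W\rho)^\circ$, and
\[
\operatorname{div}({\mathcal L}_W\rho)^\circ=(\Delta-1)W.
\]
Differentiating the condition that $h'_t$ is divergence-free therefore gives $(\Delta-1)W=B(h,h')$, where $B$ is a universal sum of contractions of $h\otimes\nabla h'$ and $\nabla h\otimes h'$.

By Kato's inequality, the Green kernel of $1-\Delta$ on vector fields is dominated by the scalar Green kernel, which has mass $1$ in each variable. So the form in (a) is an integral of rank one forms with total norm at most $C$.

For (b), take $h'_t=\dot\rho^\alpha_t$. The TT part of $\ddot\rho_0^\alpha$ vanishes by the geodesic equation. By \eqref{bergman}, the field $W=\sum W(h_\alpha,h_\alpha)$ satisfies $|(\Delta-1)W|\leq C$. Hence $|W|\leq C$, and interior elliptic estimates give $|\nabla W|\leq C$.
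\end{proof}

\begin{lemma} \label{lengths}
Let $c$ be a closed geodesic or a geodesic arc on $X\in\U$, with length in $[\frac1{20},1]$. Let $\ell(t)$ be the length of its geodesic representative along a horizontal path with velocity $h$, keeping any endpoints fixed in $\Sigma$. If $c^+$ is the $\frac18$-neighbourhood of $c$, then $|\ell'(0)|\leq C\|h\|_{L^2(c^+)}$. For the paths $\rho_t^\alpha$, we have $|\sum_\alpha\ell_\alpha''(0)|\leq C$.
\end{lemma}

\begin{proof}
We have $\ell'(0)=\frac12\int_ch(\dot c,\dot c)$, so the first claim follows from \eqref{mean-value}. The second variation is $\frac12\int_c\ddot\rho_0(\dot c,\dot c)$, plus a term quadratic in $h$, plus a term arising from the normal displacement of $c$. In curvature $-1$, the index form of a normal displacement is the square of its $H^1$ norm. So the last two terms are bounded by $C\sup_c(|h|^2+|\nabla h|^2)\leq C\|h\|^2_{L^2(c^+)}$. Now sum over $\alpha$, using \eqref{bergman} and Lemma~\ref{second-order}(b).
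\end{proof}

We turn to the global geometry of a typical surface. Let $\nu_L(X)\leq3g$ be the largest number of disjoint simple closed geodesics on $X$ that each have length at most $L$.

\begin{lemma} \label{rare}
For $L\geq1$ and every integer $s\geq0$, the set $\{\nu_L\geq s\}\subseteq\M_g$ has volume at most
\[
C^g\,(2g)!\,\frac{(L^2e^L)^s}{\lceil s/3\rceil!}.
\]
\end{lemma}

\begin{proof}
We may assume that $1\leq s\leq 3g$. Mirzakhani's integration formula and Proposition~\ref{volume-facts} bound the volume by
\[
C^g(L^2e^L)^s\sum_G\frac1{|\operatorname{Aut}G|}\prod_vV_{g_v,n_v},
\]
where $G$ runs over the stable graphs of genus $g$ with $s$ edges. Such a graph is obtained by pairing the half-edges at its $r$ vertices. So the sum is at most
\[
\sum_{r}\ \sum_{(g_v,n_v)_{v=1}^r}\frac{(2s-1)!!}{r!}\prod_{v}\frac{V_{g_v,n_v}}{n_v!},
\]
where $\sum n_v=2s$ and $\sum(2g_v-2+n_v)=2g-2$. There are at most $C^g$ terms.

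Consider a term with $r_0$ vertices of genus zero, and put $i=s-r_0$. Stability gives $3r_0\leq2s$, so $i\geq s/3$. The ratio $(2g_v-2+n_v)!/n_v!$ is at most $1$ when $g_v=0$, and at most $2^{2g_v-2+n_v}(2g_v-2)!$ otherwise. The numbers $2g_v-2$ with $g_v\geq1$ add up to $2g-2-2i$. Hence the term is at most
\[
C^g\,\frac{s!}{r_0!}\,(2g-2-2i)!\leq C^g\,i!\,\frac{(2g)!}{(2i)!}\leq C^g\,\frac{(2g)!}{i!}.\qedhere
\]
\end{proof}

Say that $X,X'\in\T$ are \emph{$K$-close} if there are maps $\phi$ between their universal covers, one in each direction, which are equivariant with respect to the markings and satisfy
\[
K^{-1}d(p,q)-K\leq d(\phi p,\phi q)\leq Kd(p,q)+K.
\]
Composing maps shows that this relation is transitive, at the cost of increasing $K$ by an amount independent of $g$. Let $\NN_K(X)$ be the number of $\gamma\in\Mod$ such that $X$ and $\gamma X$ are $K$-close. The point of the next lemma is that the base of the exponential does not depend on $K$.

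\begin{lemma} \label{counting}
For each $K\geq1$ there is an $L$ such that $\NN_K(X)\leq C^g\exp(C_K\nu_L(X))$ for all $g$ and all $X\in\U$. Consequently,
\[
\int_{\U/\Mod}\NN_K\leq C_K\,C^g\,(2g)!.
\]
\end{lemma}

\begin{proof}
Let $r\geq1$ be a parameter, and put $L_0=3Kr+K+2$ and $L=2L_0+2$. Let $a$ be the area of the part of $X$ where the injectivity radius is at most $L_0+1$. A point of this part lies on a simple essential loop of length at most $L$. Since $X\in\U$, the point is within distance $C_L$ of the corresponding closed geodesic. That geodesic belongs to or meets any largest family of disjoint simple closed geodesics of length at most $L$. Hence $a\leq C_L\nu_L(X)$.

Choose a maximal $r$-separated set $S\subset X$ and a maximal $1$-separated set $S'\subset X$. Packing discs gives
\[
|S|\leq Ce^{-r/2}g+Ca\qquad\text{and}\qquad|S'|\leq Cg.
\]
At most $Ca$ points of $S'$ have injectivity radius at most $L_0$. Form a graph on $S$ whose edges are the geodesic arcs of length at most $3r$. Its degrees are at most $C_r$. Its lift to the universal cover is connected, so it carries $\pi_1(X)$.

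A mapping class counted by $\NN_K(X)$ comes with an equivariant map $\phi$. After moving images by at most $1$, this sends $S$ to $S'$, and it sends each edge to a homotopy class of paths of length at most $L_0$. These data determine the outer automorphism of $\pi_1(X)$, and hence the mapping class. Once the image of the initial vertex of an edge is known, there are at most $Ce^{L_0}$ choices for the image of the edge.

First specify the image of one vertex and of the edges of a spanning tree. There are at most $Cg(Ce^{L_0})^{|S|}$ choices, and they determine the images of all vertices. The image of any other edge is then forced, unless its initial vertex maps to a point of injectivity radius at most $L_0$. The lower bound on distances shows that each point of $S'$ is the image of at most $C_K$ vertices. So there are at most $C_{K,r}a$ exceptional edges, and
\[
\log\NN_K(X)\leq\log(Cg)+CKre^{-r/2}g+C_{K,r}\,a.
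\]
Choose $r=r(K)$ so that the second term is at most $g$. This proves the first claim. The second follows from Lemma~\ref{rare}, because $\sum_sx^s/\lceil s/3\rceil!$ converges for every $x$.
\end{proof}

\section{The Weil--Petersson heat operator} \label{heat-operator}

\subsection{Forms of small energy}

We first confine cohomology classes to $\U$ by means of a Witten deformation \cite{wit}. The cost in energy is proportional to the number of short geodesics.

\begin{lemma} \label{witten}
For each finite index subgroup $\Gamma$ and each $k$, there is a vector space ${\mathcal W}$ of $\Gamma$-invariant Lipschitz sections of $E$, compactly supported in $\U/\Gamma$, such that $\dim{\mathcal W}=\dim H^k(\Gamma;\VV^{\otimes j})$ and
\[
\En(u)\leq C\int(\sigma+1)|u|^2\qquad\text{for all }u\in{\mathcal W}.
\]
\end{lemma}

\begin{proof}
By Proposition~\ref{wp-facts}(c), the flow of $\sum\beta(\ell_c)\nabla\ell_c$ does not shorten any geodesic of length less than $1$. It lengthens those of length less than $\frac34$ at a definite exponential rate. So it carries every compact subset of $\T/\Gamma$ into $\U/\Gamma$, and restriction of cohomology to $\U/\Gamma$ is injective.

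Choose a smooth nonincreasing function $F\geq0$ on $(\frac12,\infty)$ which equals $(\ell-\frac12)^{-1}$ near $\frac12$ and vanishes for $\ell\geq\frac34$. Put $\phi=\sum_cF(\ell_c)$. Represent a basis of the cohomology by smooth closed forms on $\T/\Gamma$. In $L^2(\U/\Gamma,e^{-2\phi})$, project them orthogonally to the closure of the flat differentials of compactly supported forms. The projections are closed and coclosed for the weighted metric, and so they are smooth. They are linearly independent, since their pairings with compactly supported closed forms are unchanged. After multiplying by $e^{-\phi}$, we obtain a space of square-integrable sections $u$ which are annihilated by $d_\phi+\Theta\wedge$ and its adjoint, where $d_\phi=d+d\phi\wedge$.

For compactly supported $v$, Witten's identity reads
\[
\|d_\phi v\|^2+\|d_\phi^*v\|^2=\|dv\|^2+\|d^*v\|^2+\Big\langle\Big(|d\phi|^2+\sum(\operatorname{Hess}\phi)_{\alpha\beta}[e^\alpha,\iota_\beta]\Big)v,v\Big\rangle.
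\]
Proposition~\ref{wp-facts}(c) gives $|d\phi|^2\geq C^{-1}\sum F'(\ell_c)^2$. By convexity, the trace norm of $\operatorname{Hess}\ell_c$ is its trace, which Lemma~\ref{lengths} bounds. So the Hessian term has norm at most $C\sum(|F'|+|F''|)(\ell_c)$. If $x$ denotes the systole minus $\frac12$, then the endomorphism in the identity is at least $C^{-1}x^{-4}-C(\sigma+1)$.

For small $s$, let $\zeta_s$ be a Lipschitz function of $x$ which vanishes for $x\leq s$, equals $1$ for $x\geq2s$, and satisfies $|d\zeta_s|\leq C/s$. Put $I(s)=\int_{s\leq x\leq2s}|u|^2$. Applying the identity to $\zeta_su$ and using Lemma~\ref{curvature}, we obtain
\[
\|d(\zeta_su)\|^2+\|d^*(\zeta_su)\|^2+C^{-1}\int x^{-4}|\zeta_su|^2\leq C\int(\sigma+1)|\zeta_su|^2+Cs^{-2}I(s).
\]
In particular, $s^{-4}I(2s)\leq C_g(\|u\|^2+s^{-2}I(s))$. Starting from $I(s)\leq\|u\|^2$, this gives first $I(s)=O(s^2)$ and then $I(s)=O(s^4)$. So the last term tends to zero with $s$, uniformly on the unit sphere of our finite-dimensional space. We may take ${\mathcal W}$ to consist of the sections $\zeta_su$ for a sufficiently small $s$.
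\end{proof}

\subsection{Surfaces with a net of points}

To measure distortion locally, we need landmarks on the surface. Let $\lambda$ be a large constant. Let $Y$ be the disjoint union over $m\geq0$ of the manifolds of tuples $(X,p_1,\ldots,p_m)$, where $X\in\T$ and $p_i\in X$. A path in $Y$ is \emph{horizontal} if it varies the metric horizontally and fixes the points in $\Sigma$.

Give $Y$ the Riemannian metric in which horizontal and vertical vectors are orthogonal, horizontal vectors have their Weil--Petersson length, and each $p_i$ carries $\lambda^{-2}$ times the hyperbolic metric. Give each fibre the law of a Poisson process of intensity $\lambda$. On each component of $Y$, the resulting measure is a constant multiple of the Riemannian volume.

Horizontal transport preserves the measure on the fibres, so the fibres are minimal. Hence $\Delta_Y=\Delta_\hor+\lambda^2\sum_i\Delta_i$, where $\Delta_\hor$ is the sum of the second derivatives along the paths $\rho_t^\alpha$. In particular, Brownian motion on $Y$ projects to Brownian motion on $\T$.

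Fix a smooth radial function $b\geq0$ on the hyperbolic plane, with integral $1$ and with support in the disc of radius $r_0=\frac1{100}$. For $X\in\U$, define the local density
\[
\den(q)=\frac1\lambda\sum_ib(d(q,p_i)).
\]
Let $\Omega\subset Y$ be the open set where $X\in\U$ and $\frac12<\den<2$ everywhere on $X$. On $\Omega$, every disc of radius $r_0$ contains one of the points, every unit disc contains at most $C\lambda$ of them, and $m\leq C\lambda g$.

\begin{lemma} \label{net}
For $\lambda\geq C$, there is a $\Mod$-invariant locally Lipschitz function $f\geq0$ on the part of $Y$ over $\U$ which vanishes outside $\Omega$ and satisfies, on every fibre,
\[
\int f^2=1\qquad\text{and}\qquad\int|\nabla f|^2\leq C\lambda e^{-\lambda/C}g.
\]
\end{lemma}

\begin{proof}
Choose a smooth function $G\geq0$ on $(\frac12,2)$ which vanishes on $J=[\frac34,\frac32]$ and equals $s^{-3}$ at small distance $s$ from either endpoint. Put $G=\infty$ elsewhere. Let $U=\int_XG(\den)\,dA$, and let $f$ be $e^{-U}$, normalised on each fibre. Since $\den$ is Lipschitz, $U$ is infinite outside $\Omega$.

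Suppose that $\frac12<\den<2$ on $B(q,10r_0)$. Then $\den$ is $C$-Lipschitz on $B(q,r_0)$. If $\den(q)$ is at small distance $s$ from an endpoint, then $\int_{B(q,r_0)}G(\den)\geq1/(Cs)$, while $G'(\den(q))^2\leq Cs^{-8}$. Hence
\begin{equation} \label{wall}
G'(\den(q))^2\exp\Big(-2\int_{B(q,10r_0)}G(\den)\Big)\leq C\,{\mathbf 1}_{\den(q)\notin J}.
\end{equation}

On $\Omega$, the derivative of $\den(q)$ in a horizontal direction $h$ is at most $C\|h\|_{L^2(B(q,1/4))}$, by \eqref{mean-value}. The derivative of $U$ with respect to $p_i$ is at most $C\lambda^{-1}\int_{B(p_i,r_0)}|G'(\den)|$. The Cauchy--Schwarz inequality now gives
\[
|\nabla U|^2\leq C\lambda\int_XG'(\den)^2\,dA.
\]
Together with \eqref{wall}, this shows that $e^{-U}$ is locally Lipschitz. Normalising replaces the horizontal derivative of $U$ by its deviation from the mean, so $\int|\nabla f|^2\leq\int f^2|\nabla U|^2$. It remains to show that $\int f^2G'(\den(q))^2\leq Ce^{-\lambda/C}$ for each $q$.

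We use the argument of the Lov\'asz local lemma \cite{erd-lov}. Divide $X$ into the Voronoi cells $X_i$ of a maximal $r_0$-separated set, and put $w_i=\exp(-2\int_{X_i}G(\den))$. Each $w_i$ is independent of the family of all but at most $D\leq C$ of the weights. Except with probability $Ce^{-\lambda/C}$, there are at most $C\lambda$ points near $X_i$, so that $\den$ is $C$-Lipschitz there. Chernoff bounds at a bounded number of points then show that $\den(X_i)\subset J$, except with probability $p=Ce^{-\lambda/C}$. In particular, $\EE(1-w_i)\leq p$.

Write $w_I=\prod_{i\in I}w_i$, and take $\lambda$ so large that $(1-2p)^D\geq\frac12$. We claim that $\EE w_{I\cup\{i\}}\geq(1-2p)\EE w_I$ whenever $i\notin I$. Let $I'$ be obtained from $I$ by deleting the at most $D$ indices on which $w_i$ depends. By induction on $|I|$,
\[
\EE[(1-w_i)w_I]\leq p\,\EE w_{I'}\leq p(1-2p)^{-D}\EE w_I\leq2p\,\EE w_I,
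\]
which proves the claim. Finally, let $I$ index the cells that miss $B(q,10r_0)$. It omits at most $C$ cells, and $w_I$ is independent of $\den(q)$. By \eqref{wall} and the claim,
\[
\EE[G'(\den(q))^2e^{-2U}]\leq Cp\,\EE w_I\leq Cp\,\EE e^{-2U}.\qedhere
\]
\end{proof}

Pull $E$ and $R$ back to $Y$, and put $\En_Y(u)=\|\nabla u\|^2+\langle Ru,u\rangle$, using all directions in $Y$. The next lemma is Gromov's inequality \cite{gro} in this setting. It holds over Teichm\"uller space, where $\theta$ is defined, but not over moduli space.

\begin{lemma} \label{gap}
Let $u$ be a compactly supported section over $\Omega$ of $E$ tensored with any flat bundle of Hilbert spaces. Then
\[
\En_Y(u)\geq\Big(\frac{(k-N)^2}{Cg}-\frac{Cg}\lambda-C\Big)\|u\|^2.
\]
\end{lemma}

\begin{proof}
Let $d_\hor=\sum e^\alpha\nabla_\alpha$, where $\nabla_\alpha$ is the derivative along the horizontal lift of $h_\alpha$. Since horizontal transport preserves the fibre measure, $d_\hor^*=-\sum\iota_\alpha\nabla_\alpha$. The Weitzenb\"ock formula for $d_\hor d_\hor^*+d_\hor^*d_\hor$ has the usual terms, and the additional term $\pm\sum e^\alpha\iota_\beta\nabla_{Z_{\alpha\beta}}$. Here $Z_{\alpha\beta}$ is the vertical part of the bracket of two horizontal lifts.

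By Lemma~\ref{second-order}, the component of $Z_{\alpha\beta}$ at $p_i$ is $\pm(W(h_\alpha,h_\beta)-W(h_\beta,h_\alpha))(p_i)$. Write $\nabla_{p_i}$ for the derivative in $p_i$, measured in the hyperbolic metric. By part (a) of that lemma, the additional term contributes at most
\[
C\sum_i\int|\nabla_{p_i}u||u|\leq\lambda^2\sum_i\|\nabla_{p_i}u\|^2+\frac{Cg}{\lambda}\|u\|^2,
\]
since $m\leq C\lambda g$. The curvature of $\VV^{\otimes j}$ is bounded as in Lemma~\ref{curvature}. Therefore
\begin{equation} \label{bochner}
\|d_\hor u\|^2+\|d_\hor^*u\|^2\leq\En_Y(u)+(Cg/\lambda+C)\|u\|^2.
\end{equation}

Let $\Lambda$ be the adjoint of $\omega\wedge$, and let $J$ denote the action of the complex structure on forms. Since $\omega\wedge=\{d_\hor,\theta\wedge\}$, on $k$-forms we have
\[
k-N=[\omega\wedge,\Lambda]=\{[d_\hor,\Lambda],\theta\wedge\}+\{d_\hor,[\theta\wedge,\Lambda]\}.
\]
The operator $[\theta\wedge,\Lambda]$ is contraction with a vector of length $|\theta|$. The K\"ahler identity $[d_\hor,\Lambda]=\pm J^{-1}d_\hor^*J$ is algebraic, because $\Lambda$ and $J$ are parallel. Pairing with $u$ and using Proposition~\ref{wp-facts}(d) gives
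\[
|k-N|\,\|u\|\leq C\sqrt g\,\big(\|d_\hor u\|+\|d_\hor^*u\|+\|d_\hor Ju\|+\|d_\hor^*Ju\|\big).
\]
Since $J$ is parallel and commutes with $R$, we have $\En_Y(Ju)=\En_Y(u)$. Now apply \eqref{bochner} to $u$ and to $Ju$.
\end{proof}

For the rest of this section, fix $\epsilon>0$ and suppose that $|k-N|\geq\epsilon g$. By Lemmas~\ref{net} and \ref{gap}, we may fix $\delta>0$ and then $\lambda$, independently of $g$, so that for large $g$,
\begin{equation} \label{choices}
\En_Y(u)\geq8\delta g\|u\|^2\quad\text{in Lemma~\ref{gap}},\qquad\int|\nabla f|^2\leq\delta g\quad\text{on each fibre}.
\end{equation}

\subsection{Truncating the heat kernel}

An \emph{arc} $a$ is a pair $i<i'$ together with a homotopy class of paths in $X$ from $p_i$ to $p_{i'}$. Arcs are transported along paths in $Y$. Let $\Phi_a\in[0,1]$ be a fixed smooth function of the geodesic length of $a$, equal to $1$ for length at most $\frac1{20}$ and to $0$ for length at least $\frac1{10}$. Call an arc \emph{active} if its length is at most $\frac1{10}$. At each point of $\Omega$ there are at most $C_\lambda g$ active arcs, and
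\begin{equation} \label{coordinates}
|\nabla\Phi_a|+|\Delta_Y\Phi_a|\leq C_\lambda,\qquad\Big|\sum_as_a\nabla\Phi_a\Big|^2\leq C_\lambda\sum_{a\text{ active}}s_a^2
\end{equation}
for all real $s_a$. The first bound follows from Lemma~\ref{lengths}. The second is dual to $\sum_a|d\Phi_a(v)|^2\leq C_\lambda|v|^2$. This holds by the same lemma, because each point of $X$ is near at most $C_\lambda$ active arcs.

Fix a smooth even real function $v_0$, supported in $[-\frac14,\frac14]$, with $L^2$ norm $1$. Let $\chi=v_0*v_0$ and $c_0=-\chi''(0)=\|v_0'\|^2$. Define the potential
\[
P=c_0\sum_a|\nabla\Phi_a|^2\leq C_\lambda g.
\]
For Brownian motion $y_t$ in $\Omega$, put $u_a(t)=\Phi_a(y_t)-\Phi_a(y_0)$. For a small time $\tau>0$, define
\begin{equation} \label{operator}
Tu(y)=\EE_y\Big[e^{\int_0^\tau P(y_t)dt}\,\prod_a\chi(u_a(\tau))\;{\mathcal P}_\tau u(y_\tau)\Big].
\end{equation}
As always, paths that leave $\Omega$ contribute zero. The product discards paths that stretch any short arc by too much. The exponential is designed to compensate for the loss that this causes on the remaining paths. To show that it does not overcompensate, we first need a tail bound.

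Let $M\geq4$ be an integer, put $\eta=\tau^{1/2-1/M}$, and let $F_t$ be the number of arcs with $|u_a(t)|>\eta$.

\begin{lemma} \label{tail}
If $\tau$ is small enough in terms of $\lambda$ and $M$, then $\EE_y[\tau^{-MF_s}]\leq e^{\tau g}$ for all $y\in\Omega$ and $s\leq\tau$.
\end{lemma}

\begin{proof}
Put $\kappa=\tau^{-1/2}$, so that $\kappa\eta=\tau^{-1/M}$. For $0\leq t\leq s$, define
\[
w(t,u)=1+\alpha(t)(\cosh\kappa u-1),\qquad\alpha(t)=4\tau^{-M}e^{-\kappa\eta}\,e^{B\kappa^2(s-t)},
\]
where $B$ will depend only on $\lambda$. For small $\tau$ we have $\alpha\leq\tau^2$, and $w(s,u)\geq\tau^{-M}$ whenever $|u|>\eta$. Write $l=\log w$ and $\vartheta=1-1/w\in[0,1]$. Then
\[
\partial_tl=-B\kappa^2\vartheta,\qquad|l'|\leq\kappa(\vartheta+\alpha),\qquad l''\leq\kappa^2(\vartheta+\alpha).
\]
Consider $\Psi(t,y')=\prod_aw(t,\Phi_a(y')-\Phi_a(y))$ on the universal cover of $\Omega$. Locally, only finitely many factors differ from $1$. By \eqref{coordinates},
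\[
\frac{(\partial_t+\Delta_Y)\Psi}{\Psi}\leq-B\kappa^2\sum_a\vartheta_a+C_\lambda\kappa^2\sum_{a\text{ active}}(\vartheta_a+\alpha).
\]
If $B$ is large and $\tau$ is then small, this is at most $g$. So $e^{-gt}\Psi(t,y_t)$, stopped on leaving $\Omega$, is a supermartingale. It starts at $1$, and $\Psi(s,y_s)\geq\tau^{-MF_s}$.
\end{proof}

\begin{lemma} \label{norm}
There is a $\tau>0$, independent of $g$, such that for large $g$ the operator $T$ on $L^2(\Omega;E)$ has norm at most $e^{-4\delta\tau g}$.
\end{lemma}

\begin{proof}
We place $T$ in a holomorphic family and estimate it on two circles. Let $\psi_0(u)=\zeta(u/\eta)\log\chi(u)$, where $\zeta$ is a fixed smooth even function that equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. Let $\psi_1=\chi e^{-\psi_0}-1$, which vanishes on $[-\eta,\eta]$. For $z\in\mathbb C$, put
\[
\chi_z=e^{z\psi_0}(1+z^M\psi_1).
\]
Define $T(z)$ by replacing $P$ with $zP$ and $\chi$ with $\chi_z$ in \eqref{operator}. Then $T(z)$ is holomorphic in $z$, and $T(1)=T$. Below, $\tau$ is small in terms of $\lambda$ and $M$, and the constants $C_\lambda$ do not depend on $M$.

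\emph{The circle $|z|=\tau^{3/M}$.} Consider the algebra of Fourier transforms of finite measures on $\R$, with the total variation norm. This norm is invariant under dilation, and the functions $\eta^{-2}\psi_0(\eta u)$ are bounded in $C^2$ and supported in $[-2,2]$. So $\psi_0$ has norm at most $C\eta^2$, and $\psi_1$ has norm at most $3$. Hence
\[
\chi_z(u)-1=\int e^{i\xi u}\,d\mu(\xi),\qquad\|\mu\|\leq C(|z|\eta^2+|z|^M)\leq C\tau^{1+1/M}.
\]
Since $\chi_z(0)=1$, we have $\int d\mu=0$. It follows that
\[
\chi_z(t-s)=\chi_z(t)\chi_z(-s)-(\chi_z(t)-1)(\chi_z(-s)-1)+\int(e^{i\xi t}-1)(e^{-i\xi s}-1)\,d\mu.
\]
This expresses $\chi_z(t-s)$ as an inner product $\langle v_1(t),v_2(s)\rangle$ in $\mathbb C^2\oplus L^2(|\mu|)$. Here $v_1(0)=v_2(0)$ is a unit vector, and $|v_1|^2,|v_2|^2\leq1+8\|\mu\|$.

Take the tensor product of one copy of this Hilbert space for each arc, relative to that unit vector. These tensor products form a flat bundle over $\Omega$, whose monodromy permutes the factors. The sections $\bigotimes_av_1(\Phi_a)$ and $\bigotimes_av_2(\Phi_a)$ have norm at most $\exp(C_\lambda\|\mu\|g)$. By the Feynman--Kac formula, $T(z)$ is obtained by tensoring with the first section, applying the time $\tau$ semigroup of $\nabla^*\nabla+R-zP$ on the twisted bundle, and pairing with the second section. So \eqref{choices} gives
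\begin{equation} \label{inner}
\log\|T(z)\|\leq-8\delta\tau g+C_\lambda\tau^{1+1/M}g.
\end{equation}

\emph{The circle $|z|=\tau^{-1/4}$.} Here we discard all cancellation. By Lemma~\ref{curvature}, the weight of a path in $T(z)$ has norm at most
\[
e^{C\tau g}\,e^{S\operatorname{Re}z}\,\tau^{-MF_\tau/3},\qquad\text{where }S=\sum_a\psi_0(u_a(\tau))+\int_0^\tau P\,dt.
\]
It\^o's formula gives
\[
S={\mathfrak m}_\tau+\int_0^\tau\sum_a\Big(\psi_0'(u_a)\Delta_Y\Phi_a+(\psi_0''(u_a)+c_0)|\nabla\Phi_a|^2\Big)dt,
\]
where ${\mathfrak m}$ is a martingale. We have $|\psi_0'|\leq C\eta$ and $|\psi_0''|\leq C$ everywhere, and $|\psi_0''+c_0|\leq C\eta$ on $[-\eta,\eta]$. So \eqref{coordinates} gives
\[
\langle{\mathfrak m}\rangle_\tau\leq C_\lambda\eta^2\tau g\qquad\text{and}\qquad|S-{\mathfrak m}_\tau|\leq C_\lambda\eta\tau g+C_\lambda\int_0^\tau F_t\,dt.
\]
Note that $|z|\eta\leq1$. By H\"older's inequality, the expected weight is at most
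\[
e^{C_\lambda\tau g}\;\EE\big[e^{3{\mathfrak m}_\tau\operatorname{Re}z}\big]^{1/3}\;\EE\big[e^{C_\lambda|z|\int_0^\tau F_tdt}\big]^{1/3}\;\EE\big[\tau^{-MF_\tau}\big]^{1/3}.
\]
The first expectation is at most $e^{C_\lambda\tau g}$, by the bound on the quadratic variation. Since $C_\lambda|z|\tau\leq1$, Jensen's inequality bounds the second by $\sup_{t\leq\tau}\EE e^{F_t}$. So Lemma~\ref{tail} bounds each of the last two expectations by $e^{\tau g}$. The dominating weight is invariant under time reversal, so Schur's test gives
\begin{equation} \label{outer}
\log\|T(z)\|\leq C_\lambda\tau g.
\end{equation}

Apply Hadamard's three circles theorem to the matrix coefficients of $T(z)$. At $z=1$, it gives weight $12/(M+12)$ to \eqref{outer} and the remaining weight to \eqref{inner}. Choose $M$ so large that this weight is at most $\frac14$ and the contribution of \eqref{outer} is at most $\delta\tau g$. Then choose $\tau$ so small that the error term in \eqref{inner} is at most $\delta\tau g$. We obtain $\log\|T\|\leq(-6+1+1)\delta\tau g$.
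\end{proof}

Fix this value of $\tau$. We now remove the auxiliary points by putting
\[
\widetilde Qu(X)=\int_{\text{fibre over }X}f\,T(fu)
\]
for sections $u$ of $E$ over $\U$. This operator commutes with $\Mod$. For a finite index subgroup $\Gamma$, let $Q$ be the operator given by the same formula on $\Gamma$-invariant sections.

\begin{proposition} \label{summary}
For large $g$, the operator $\widetilde Q$ has a kernel with the following properties.
\begin{enumerate}
\item[(a)] $\widetilde Q(X,X')=0$ unless $X$ and $X'$ are $C$-close.
\item[(b)] $\int_\U|\widetilde Q(X,X')|_\HS^2\,dX'\leq C_\epsilon^g$ for almost every $X$.
\item[(c)] The norm of $\widetilde Q$ on $L^2(\U;E)$ is at most $e^{-4\delta\tau g}$.
\item[(d)] The operator $Q$ is positive. If $u$ is Lipschitz, compactly supported in $\U/\Gamma$ and of norm $1$, then
\[
\langle Qu,u\rangle\geq\exp\big(-\tau(\En(u)+\delta g)\big).
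\]
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that a path has nonzero weight in \eqref{operator}. Since $\chi$ is supported in $[-\frac12,\frac12]$, an arc of length at most $\frac1{20}$ at either end of the path has length less than $\frac1{10}$ at the other end. The lifts of the points $p_i$ are $r_0$-dense in both universal covers, and the path matches them equivariantly. Two lifts at distance $x$ are joined by a chain of at most $x/r_0+1$ steps between lifts, each of length at most $3r_0$. So the corresponding lifts on the other surface are at distance at most $10x+1$. This holds in both directions, which proves (a).

For (b), the weight of a path has norm at most $e^{C_\lambda\tau g}$, and $2f(y_0)f(y_\tau)\leq f(y_0)^2+f(y_\tau)^2$. Use the normalisation of $f$, time reversal, and the fact that $y_t$ projects to Brownian motion on $\T$. This gives
\[
|\langle\widetilde Qu,u'\rangle|\leq e^{C_\lambda\tau g}\iint p_\tau(X,X')|u(X')||u'(X)|.
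\]
So $\widetilde Q$ has a kernel, whose operator norm is at most $e^{C_\lambda\tau g}p_\tau$. The rank of $E$ is at most $C^g$, and $\int p_\tau(X,X')^2dX'=p_{2\tau}(X,X)$. Now apply \eqref{heat-bound}.

Part (c) follows from Lemma~\ref{norm}, since $u\mapsto fu$ is an isometry.

For (d), we have $\chi(t-s)=\langle v_0(\cdot-t),v_0(\cdot-s)\rangle$. As before, $v=\bigotimes_av_0(\cdot-\Phi_a)$ is a section of a flat bundle of Hilbert spaces, and both are $\Mod$-equivariant. It satisfies
\[
|v|=1,\qquad\langle\nabla v,v\rangle=0,\qquad|\nabla v|^2=P.
\]
Let $H=\nabla^*\nabla+R-P$ on the twisted bundle over $\Omega/\Gamma$, with Dirichlet conditions. Then $Q$ is the compression of $e^{-\tau H}$ by the isometry $u\mapsto fu\otimes v$, so it is positive. The section $fu\otimes v$ is Lipschitz and vanishes on the boundary, so it lies in the form domain of $H$. When we expand its energy, the term $|\nabla v|^2$ cancels $P$. The cross terms vanish, because $\int f\,\nabla_\hor f=0$ on each fibre. Hence
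\[
\langle H(fu\otimes v),fu\otimes v\rangle=\En(u)+\int|u|^2|\nabla f|^2\leq\En(u)+\delta g,
\]
by \eqref{choices}. Jensen's inequality for the spectral measure of $H$ completes the proof.
\end{proof}

\section{Applications to the cohomology of moduli spaces of curves} \label{applications}

\subsection{Mapping class groups}

We can now prove Theorem~\ref{general}, which bounds $\dim H^k(\Gamma;\VV^{\otimes j})$ by $[\Mod:\Gamma]\,e^{-Ag}(2g)!$ when $|k-N|\geq\epsilon g$.

\begin{proof}[Proof of Theorem~\ref{general}]
Fix $\delta$, $\lambda$ and $\tau$ as in Section~\ref{heat-operator}. They depend only on $\epsilon$ and $j$. For an integer $p\geq1$, the kernel of $Q^p$ is $\sum_{\gamma\in\Gamma}\widetilde Q^p(X,\gamma X')\gamma$. By Proposition~\ref{summary}(a), any two contributing points $\gamma X'$ and $\gamma'X'$ are both close to $X$, with a constant that depends only on $p$. Then $X$ and $\gamma'\gamma^{-1}X$ are $K$-close for some $K=K(p)$. So the sum has at most $\NN_K(X)$ nonzero terms. The Cauchy--Schwarz inequality and parts (b) and (c) of the proposition give
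\begin{equation} \label{hilbert-schmidt}
\|{\mathbf 1}_BQ^p\|_\HS^2\leq C_\epsilon^g\,e^{-8(p-1)\delta\tau g}\int_B\NN_{K(p)}
\end{equation}
for every measurable set $B\subseteq\U/\Gamma$.

Let ${\mathcal W}$ be the space from Lemma~\ref{witten}, and let $\delta'\in(0,1)$ be a small constant. Diagonalise the quadratic form $\int_{\sigma\geq\delta'g}|u|^2$ on ${\mathcal W}$. This gives a decomposition ${\mathcal W}={\mathcal W}'\oplus{\mathcal W}''$, where the form is at most $\delta'\|u\|^2$ on ${\mathcal W}'$ and at least $\delta'\|u\|^2$ on ${\mathcal W}''$.

Since $\sigma\leq3g$, on ${\m{W}}'$ we have $\En(u)\leq C(4\delta'g+1)\|u\|^2$. Choose $\delta'$ so that this is at most $\delta g\|u\|^2$ for large $g$. By Proposition~\ref{summary}(d) and the min-max principle, $Q$ has at least $\dim{\mathcal W}'$ eigenvalues of size at least $e^{-2\delta\tau g}$. Apply \eqref{hilbert-schmidt} with $B=\U/\Gamma$, together with Lemma~\ref{counting}, to obtain
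\[
\dim{\mathcal W}'\leq e^{4p\delta\tau g}\|Q^p\|^2_\HS\leq[\Mod:\Gamma]\;C_p\,C_\epsilon^g\,e^{-4p\delta\tau g}\,(2g)!.
\]
Crucially, $C_\epsilon$ does not depend on $p$. Fixing a sufficiently large $p$, we find that $\dim{\mathcal W}'\leq\frac12[\Mod:\Gamma]\,e^{-Ag}(2g)!$ for large $g$.

To bound ${\mathcal W}''$, let $\zeta$ be a function of $\sigma/(\delta'g)$ with values in $[0,1]$, which equals $1$ where $\sigma\geq\delta'g$ and vanishes outside $B=\{\sigma\geq\delta'g/2\}$. Lemma~\ref{lengths} gives $|\nabla\sigma|\leq Cg$, so we can arrange that $|\nabla\zeta|\leq C/\delta'$. For $u\in{\mathcal W}''$ we have $\|\zeta u\|^2\geq\delta'\|u\|^2$. Lemma~\ref{curvature} then gives $\En(\zeta u)\leq C_\epsilon g\|\zeta u\|^2$. So $\zeta{\mathcal W}''$ is a space of sections supported in $B$, with the same dimension as ${\mathcal W}''$, on which $\langle Qv,v\rangle\geq C_\epsilon^{-g}\|v\|^2$. Hence
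\[
\dim{\mathcal W}''\leq C_\epsilon^g\,\|{\mathbf 1}_BQ\|_\HS^2\leq C_\epsilon^g\,\operatorname{vol}(B),
\]
by \eqref{hilbert-schmidt} with $p=1$ and the pointwise bound in Lemma~\ref{counting}. On $B$ we have $\nu_1\geq\delta'g/2$. So Lemma~\ref{rare} gives
\[
\dim{\mathcal W}''\leq[\Mod:\Gamma]\;\frac{C_\epsilon^g\,(2g)!}{\lceil\delta'g/6\rceil!}.
\]
For large $g$, this too is at most $\frac12[\Mod:\Gamma]\,e^{-Ag}(2g)!$.
\end{proof}

\subsection{Betti numbers}

Theorem~\ref{main} asserts the corresponding bound for $\M_{g,n}$, and Theorem~\ref{concentration} compares it with the total Betti number.

\begin{proof}[Proof of Theorem~\ref{main}]
The fibre of the orbifold fibration $\M_{g,n}\to\M_g$ is the space of configurations of $n$ ordered points in $\Sigma$. Its cohomology is computed by the Leray spectral sequence of its inclusion into $\Sigma^n$, which is natural under diffeomorphisms \cite{tot}. The initial page is a sum of at most $n!$ shifted copies of spaces $H^*(\Sigma^i)$ with $i\leq n$. Each of these is a sum of at most $3^n$ tensor powers $\VV^{\otimes j}$ with $j\leq n$. Such representations are semisimple, so their subquotients are direct summands. The Serre spectral sequence therefore gives
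\[
b_k(\M_{g,n})\leq n!\,3^n\sum_{q=0}^{2n}\ \max_{j\leq n}\ \dim H^{k-q}(\Mod;\VV^{\otimes j}).
\]
Apply Theorem~\ref{general} with $\epsilon/2$ and $A+1$, and sum over the $O(g)$ relevant values of $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{concentration}]
By \eqref{harer-zagier}, the total Betti number is at least $e^{-4g}(2g)!$ for large $g$. For each positive integer $i$, Theorem~\ref{main} with $\epsilon=1/i$ and $A=i+4$ gives the required inequality with $\epsilon_g=1/i$, for all $g\geq g_i$. We may assume that $g_i$ is strictly increasing, and we put $\epsilon_g=1/i$ for $g_i\leq g<g_{i+1}$. The last claim follows because there are only $O(g)$ degrees.
\end{proof}

\subsection{Ribbon graphs}

For $n\geq1$, the space of metric ribbon graphs of type $(g,n)$ is homeomorphic to $\M_{g,n}\times\R_+^n$ \cite{bow-eps,kon}, and a graph with $e$ edges gives an open cell of dimension $e$. By Poincar\'e duality, the ribbon graph complex has homology of dimension $b_{6g-6+3n-e}(\M_{g,n})$ in the degree spanned by graphs with $e$ edges. The number $e$ ranges from $2g-1+n$, for graphs with one vertex, to $6g-6+3n$, for trivalent graphs. Only the trivalent graphs contribute to Kontsevich's formula for the $\psi$-class intersection numbers. In contrast, Theorem~\ref{concentration} shows that for $n=1$, almost all of the homology is carried by graphs with $3g+o(g)$ edges. These graphs have $g+o(g)$ vertices, and their average degree tends to six.

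We have not proved that almost all of the cohomology lies in the single degree $3g-3$, as the $L^2$ theory suggests. Our argument needs a spectral gap proportional to $g$, and Gromov's inequality supplies such a gap only at distance proportional to $g$ from the middle degree. Whether $b_{3g-3}(\M_g)\sim|e(\M_g)|$ remains open.

\end{document}
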